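\documentclass[12pt]{amsart}
\usepackage{latexsym,amssymb,amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}

\def\lra{\longrightarrow}
\def\cO{\mathcal{O}}\def\cF{\mathcal{F}}\def\cD{\mathcal{D}}
\def\cN{\mathcal{N}}\def\cW{\mathcal{W}}
\def\PP{\mathbf{P}}\def\CC{\mathbf{C}}\def\ZZ{\mathbf{Z}}\def\QQ{\mathbf{Q}}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Rationally connected moduli spaces of K3 surfaces]{Rationally connected moduli spaces of K3 surfaces \\ from Fano threefolds of genus twelve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of polarized complex K3 surfaces of genus $g$ is rationally connected for every $g\le 28$, and for $g=30$ and $34$. The rational curves we use are bases of K3 fibrations on Calabi--Yau threefolds, which we obtain by smoothing the union of two blown-up Fano threefolds of genus twelve.
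\end{abstract}

\maketitle

\section{Introduction}

The moduli space $\cF_g$ of complex K3 surfaces with a primitive polarization of degree $2g-2$ is an irreducible variety of dimension $19$. A basic problem is to determine for which $g$ two general such surfaces can be joined by a rational curve in $\cF_g$. Gritsenko, Hulek and Sankaran \cite{ghs} showed that this fails for $g\ge 41$, with four possible exceptions. In low genus the positive answers come from unirationality theorems, proved one genus at a time. They are classical or due to Mukai for $g\le 13$ and $g=16,18,20$, and due to Nuer \cite{nu} and Farkas--Verra \cite{fv} for $g=14$ and $22$. We refer to the account in \cite[\S 2]{st}, which also lists $g=17$. Meng \cite{me1,me2} recently added $g=15$ and $21$. This leaves $g=19$ as the first open case. Above $22$, the only case we have found in the literature is $g=33$, in \cite{ka}.

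We prove here that {\it $\cF_g$ is rationally connected for all $g\le 28$, and for $g=30$ and $34$} (Theorem \ref{main}). No projective model of the general surface is needed. We start from a pencil of hyperplane sections of a Fano threefold of genus $12$, whose base curve has two components. Its members carry polarizations of higher genus $g$, so the pencil defines a rational curve inside a Noether--Lefschetz divisor of $\cF_g$. We find two such pencils with a common member, lying on different branches of that divisor. The union of their total spaces can be smoothed to a Calabi--Yau threefold with a K3 fibration. The resulting rational curves sweep out a dense subset of $\cF_g$, and they all meet a fixed unirational divisor.

\medskip
The situation is now the following.\medskip

\begin{center}
\begin{tabular}{|c|l|}\hline
$g\le 18$, $\ 20\le g\le 22$, $\ g=33$ & unirational, see above \\
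$g=19$, $\ 23\le g\le 28$, $\ g=30,34$ & rationally connected (Theorem \ref{main}) \\
other $g\le 40$, $\ g=42,45,46,48$ & not decided here \\
all remaining $g$ & not uniruled \cite{ghs} \\ \hline
\end{tabular}
\end{center}

\medskip
Several ingredients have a history. Bruno and Verra \cite{bv} proved that $\mathcal{M}_{15}$ is rationally connected by joining its general point to a unirational divisor. The smoothing of two threefolds glued along a K3 surface rests on a theorem of Kawamata and Namikawa \cite{kn}, and was studied by Tyurin \cite{ty} and Lee \cite{lee}. Anticanonical pencils with reducible base curve appear among the building blocks of \cite{chnp}. Unirational Noether--Lefschetz loci are obtained from curves on Mukai varieties in \cite{fhm,hs}.

\medskip\noindent {\it Structure of the paper}.

Section 2 fixes the notation and gives a numerical criterion for the irreducibility of curves on a K3 surface.

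Section 3 explains how two pencils with a common member lead to rational connectedness.

Section 4 embeds certain K3 surfaces of higher Picard number in Fano threefolds.

Section 5 provides the unirational divisors.

In Section 6 we construct the pencils and prove the main result.

\section{Picard lattices and Noether--Lefschetz divisors}

We work over $\CC$, and refer to \cite{hu} for the general theory of K3 surfaces. A variety is called rationally connected if it has a smooth projective model with that property.

Fix a primitive vector $L$ of square $2g-2$ in the K3 lattice. Let $\cD$ be a connected component of the period domain of $L^\perp$. We identify $\cF_g$ with the usual arithmetic quotient of $\cD$, a normal quasi-projective variety with quotient singularities. For a sublattice $\Lambda\ni L$ of signature $(1,\rho-1)$, the periods orthogonal to $\Lambda$ form a connected submanifold $\cD(\Lambda)\subset\cD$ of codimension $\rho-1$. Every even lattice of signature $(1,\rho-1)$ with $\rho\le 10$ has a primitive embedding in the K3 lattice, unique up to isometry, and is the Picard lattice of some K3 surface.

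For $l>0$ we denote by $\cN_{g,l}\subset\cF_g$ the irreducible divisor which is the image of $\cD(\langle L,R\rangle)$, where $\langle L,R\rangle$ is primitive and
$$L\cdot R=l,\qquad R^2=-2.$$

We will use the following results of Saint-Donat \cite{sd}. Let $B$ be a primitive nef class on a K3 surface $S$, with $B^2=2b-2\ge 0$. Then $H^1(S,B)=0$. The system $|B|$ is base point free and contains a smooth irreducible curve, unless
\begin{equation}\label{sd}
b\ge 2\quad\text{and}\quad B=bE+C',
\end{equation}
with $E$ an elliptic curve and $C'$ a smooth rational curve. If $B$ is ample, $B^2=6$ and there is no elliptic curve of degree at most two, then $|B|$ embeds $S$ in $\PP^4$ as the intersection of a quadric and a cubic.

\medskip
Let $\Lambda=\langle P,P'\rangle$ be a primitive sublattice of $\Pic(S)$ of signature $(1,1)$, with discriminant $\delta=(P\cdot P')^2-P^2P'^2$. The orthogonal projection $\xi_\Lambda\in\Lambda\otimes\QQ$ of a class $\xi\in\Pic(S)$ satisfies
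\begin{equation}\label{proj}
\delta\,\xi_\Lambda^2=2(P\cdot P')(P\cdot\xi)(P'\cdot\xi)-P'^2(P\cdot\xi)^2-P^2(P'\cdot\xi)^2.
\end{equation}
By the Hodge index theorem,
$$q_\Lambda(\xi)=\xi_\Lambda^2-\xi^2$$
is a positive definite quadratic form on $\Pic(S)/\Lambda$. We call its least nonzero value the {\it gap} of $\Lambda$. The gap is infinite if $\Lambda=\Pic(S)$.

\begin{lemm}\label{gap}
Let $\Lambda=\langle P,C\rangle\subset\Pic(S)$ be primitive, with gap greater than $2$. Suppose that $P$ is nef, $P^2=2e>0$, $P\cdot C=m>0$ and $C^2=-2$.
\begin{enumerate}
\item $P$ is ample, and $(P\cdot\xi)^2>4e$ for each nonzero $\xi\in\Pic(S)$ with $\xi^2=0$.
\item $C$ is the class of a smooth rational curve, and $P+xC$ is ample for $0\le x<m/2$.
\item If $\Lambda=\langle P,B\rangle$ with $P\cdot B>0$ and $B^2\ge 0$, then $B$ is nef, unless it is the image of $P$ by the reflection in a class of square $-2$.
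\end{enumerate}
\end{lemm}

\proof Put $\delta(\xi)=(P\cdot\xi)^2-2e\,\xi^2$. If $\xi\in\Lambda$ is not a multiple of $P$, then $\delta(\xi)\ge\delta=m^2+4e$. If $\xi\notin\Lambda$, then $\delta(\xi)\ge 2e\,q_\Lambda(\xi)>4e$. A class of square $-2$ orthogonal to $P$ would have $\delta(\xi)=4e$, so (1) follows.

By Riemann--Roch $C$ is effective. It has an irreducible component $C'$ with $j=-C\cdot C'>0$. Then $C'^2=-2$ and $0<c=P\cdot C'\le m$. By \eqref{proj},
$$\delta\,(C'_\Lambda)^2=2c^2-2mcj-2ej^2<0.$$
Hence $q_\Lambda(C')<2$, so $C'\in\Lambda$. Now $\delta(C')\ge\delta$ gives $c=m$, and $C=C'$. The ampleness in (2) follows from Nakai's criterion.

Finally, suppose that $B\cdot C'<0$ for a smooth rational curve $C'$. Then $C'_\Lambda$ is orthogonal to $P+xB$ for some $x>0$, and this class has positive square. So $(C'_\Lambda)^2<0$, and again $C'\in\Lambda$. The reflected class $B'=B+(B\cdot C')C'\in\Lambda$ has the same square as $B$, and $0<P\cdot B'<P\cdot B$. Thus $\delta(B')<\delta$, and $B'$ is a multiple of $P$. Being primitive, it equals $P$. \qed

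\section{Two pencils and a smoothing}

Borrowing a word from \cite{chnp}, we call {\it block} a pair $(Z,S)$, where $Z$ is a smooth projective threefold with $H^1(\cO_Z)=H^2(\cO_Z)=0$, and $S\in|-K_Z|$ is a smooth K3 surface with trivial normal bundle. Then $|S|$ is a base point free pencil. Suppose that $S$ is marked and that $L$ is the restriction of an ample class on $Z$. The members of the pencil close to $S$ then define a holomorphic germ $c:(\CC,0)\to\cD$, the {\it period curve} of the block.

\begin{theo}\label{crit}
Let $\Lambda_1,\Lambda_2,\Lambda_3$ be primitive rank two sublattices of the K3 lattice containing $L$, whose sum has rank four, and let $s_0\in\cD$ be orthogonal to all three. Suppose that for $i=1,2$ there is a holomorphic family of blocks $(Z_{i,s},S_s)$, for $s$ in a neighbourhood of $s_0$ in $\cD(\Lambda_i)$, where $S_s$ is marked with period $s$. Suppose moreover that:
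\begin{enumerate}
\item[(a)] $L$ is the restriction of an ample class on $Z_{i,s}$, and the period curve $c_{i,s}$ lies in $\cD(\Lambda_i)$;
\item[(b)] $c_{1,s_0}$ lies neither in $\cD(\Lambda_2)$ nor in $\cD(\Lambda_3)$, and $c_{2,s_0}$ does not lie in $\cD(\Lambda_1)$.
\end{enumerate}
If the image $\cN$ of $\cD(\Lambda_3)$ in $\cF_g$ is rationally connected, then so is $\cF_g$.
\end{theo}

\proof Say that a point of $\cF_g$ is {\it joined to $\cN$} if it lies in the image of a morphism from a Zariski open subset of $\PP^1$, and this image meets $\cN$. We assume that $\cF_g$ is not rationally connected and derive a contradiction.

\medskip\noindent {\bf First step}. The points joined to $\cN$ lie in a countable union of proper closed subvarieties.

Let $\tilde\cF$ be a smooth projective compactification of a resolution of $\cF_g$ which is an isomorphism over the smooth locus. Quotient singularities are log terminal, so the fibers of the resolution are rationally chain connected \cite[Corollary 1.5]{hm}. The closure $\tilde\cN$ of the strict transform of $\cN$ is rationally chain connected as well. Hence the smooth points of $\cF_g$ joined to $\cN$ can all be connected to one point of $\tilde\cN$ by chains of rational curves in $\tilde\cF$.

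The base of the maximal rationally connected fibration of $\tilde\cF$ has positive dimension, and a very general fiber contains every rational curve that meets it \cite[IV.5]{ko2}. So these points either lie in one such fiber, or avoid all such fibers. This proves the claim.

Taking preimages, we get a countable collection $\mathcal{S}$ of proper irreducible closed analytic subsets of $\cD$, which cover the periods of all the points joined to $\cN$.

\medskip\noindent {\bf Second step}. We choose the common member of the two pencils.

The manifold $\cD_{12}=\cD(\Lambda_1+\Lambda_2)$ is a hypersurface in $\cD(\Lambda_1)$ and in $\cD(\Lambda_2)$, and it is not contained in $\cD(\Lambda_3)$. Let $s\in\cD_{12}$ be very general and close to $s_0$. Then $s\notin\cD(\Lambda_3)$, and:
\begin{itemize}
\item[$(*)$] for $\Sigma\in\mathcal{S}$ and $i=1,2$, each irreducible component of $\Sigma\cap\cD(\Lambda_i)$ through $s$ contains $\cD_{12}$.
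\end{itemize}
Since $c_{i,s}(u)$ is holomorphic in $(s,u)$, condition (b) still holds at $s$. An equation of $\cD(\Lambda_3)$ has an isolated zero on $c_{1,s_0}$ at $u=0$. By Hurwitz's theorem it vanishes on $c_{1,s}$ at some small $u$, and $u\ne0$ because $s\notin\cD(\Lambda_3)$.

Write $Z_i=Z_{i,s}$ and $S=S_s$. We have found a smooth member $S'\neq S$ of the pencil on $Z_1$ with period in $\cD(\Lambda_3)$, while the neighbouring members have their periods outside $\cD(\Lambda_3)$.

\medskip\noindent {\bf Third step}. We glue and smooth.

Let $W_0$ be the normal crossing union of $Z_1$ and $Z_2$ along $S$. By (a), it has an ample line bundle restricting to $L$ on $S$. Its dualizing sheaf is trivial. It is $d$-semistable, since $N_{S/Z_1}\otimes N_{S/Z_2}$ is trivial. The sequence
$$0\lra\cO_{W_0}\lra\cO_{Z_1}\oplus\cO_{Z_2}\lra\cO_S\lra0$$
gives $H^1(\cO_{W_0})=H^2(\cO_{W_0})=0$.

A projective $d$-semistable normal crossing threefold with trivial dualizing sheaf and $H^2(\cO)=0$, whose components have $H^1(\cO)=0$, admits a semistable smoothing \cite[Theorem 4.2]{kn}. So there is a proper flat map $t:\cW\to\Delta$ from a smooth fourfold to a disc, with central fiber $W_0$ and smooth fibers $W_t$ for $t\ne0$. After shrinking $\Delta$, the ample line bundle extends to a relatively ample one, because $H^2(\cO_{W_0})=0$. By semicontinuity $H^1(\cO_{W_t})=0$.

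\medskip\noindent {\bf Fourth step}. We deform $S$ and $S'$ inside $\cW$.

Their normal bundles in $\cW$ are extensions of $\cO$ by $\cO$, hence trivial, with vanishing $H^1$. So their deformations are parametrized by smooth surface germs $U$ and $U'$, and fill disjoint neighbourhoods of $S$ and $S'$. The deformed surfaces are K3 surfaces with primitive polarizations of genus $g$. The function $t$ is constant on each of them, so it descends to nonconstant functions on $U$ and $U'$.

In $U'$, the locus $t=0$ consists of members of the pencil on $Z_1$. The periods in $\cD(\Lambda_3)$ cut out a curve through $[S']$, which by the second step is not contained in that locus. So $t$ takes all small values on this curve. In other words, for all small $t$ there is a surface $T'\subset W_t$ close to $S'$ whose moduli point lies in $\cN$.

Now let $T\subset W_t$ be given by a point of $U$, with $t\neq0$ small. Its normal bundle in $W_t$ is trivial and $H^1(\cO_{W_t})=0$, so $T$ is a fiber of a morphism $W_t\to\PP^1$ with connected fibers. The same holds for $T'$. As $T$ and $T'$ are disjoint, the first morphism contracts the general fiber of the second, so the two pencils coincide. Their smooth members form an algebraic family of polarized K3 surfaces over an open subset of $\PP^1$. Hence the moduli point of $T$ is joined to $\cN$.

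\medskip\noindent {\bf Fifth step}. We conclude.

Let $p:U\to\cD$ be the period map. By the fourth step, $U\setminus\{t=0\}$ is covered by the closed analytic sets $p^{-1}(\Sigma)$, for $\Sigma\in\mathcal{S}$. By Baire's theorem $p(U)\subset\Sigma$ for a single $\Sigma$.

The germ $U$ contains the members of both pencils close to $S$. So $c_{i,s}$ lies in an irreducible component of $\Sigma\cap\cD(\Lambda_i)$ through $s$. This component contains $\cD_{12}$ by $(*)$, and differs from it by (b). It is therefore the whole of $\cD(\Lambda_i)$. Thus $\Sigma$ contains the two distinct hypersurfaces $\cD(\Lambda_1)$ and $\cD(\Lambda_2)$, which is impossible for a proper irreducible analytic subset of $\cD$. \qed

\medskip\noindent {\it Comments}. We smooth the threefolds rather than the curves they define in $\cF_g$. For this reason we need no information on the singular members of the pencils, or on the boundary of $\cF_g$.

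\section{Sextic K3 surfaces and Fano threefolds}

We need to embed K3 surfaces with prescribed Picard lattices in Fano threefolds. Mukai \cite{mu} states such a result for all Brill--Noether general K3 surfaces, but the authors of \cite{bkm} report that they do not know how to prove it in this generality. We give a direct argument for the surfaces we need. It reverses classical projections of Fano threefolds onto a quadric, for which see \cite{ip,ta}. K3 lattices are used in a similar way to construct Sarkisov links in \cite{acm}.

Let $\Theta=\langle h,C\rangle$ be the lattice with $h^2=6$, $h\cdot C=n$ and $C^2=-2$, where $3\le n\le6$. Put $H=h+jC$, with $j$ as in the following table.
$$\begin{array}{ccccc}
n & 3&4&5&6\\
j & 1&2&2&2\\
H^2 & 10&14&18&22\\
H\cdot C & 1&0&1&2
\end{array}$$

\begin{prop}\label{link}
Let $S$ be a K3 surface such that $\Theta\subset\Pic(S)$ is primitive, with gap greater than $2$, and $h$ is nef. There is a Fano threefold $Y$ with $\Pic(Y)=\ZZ H$ and $-K_Y=(3-j)H$, with the following properties.

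If $n\ne4$, then $Y$ is smooth and contains $(S,H)$ as an anticanonical divisor.

If $n=4$, then $Y$ is factorial and terminal, and contains as an anticanonical divisor the nodal surface obtained from $(S,H)$ by contracting $C$.
\end{prop}

\proof By Lemma \ref{gap}, $h$ is ample, $C$ is a smooth rational curve, and nonzero effective classes of square zero have degree at least $4$. So $S\subset\PP^4$ is a cubic section of a quadric $Q$. This quadric is smooth. Otherwise it would contain a plane, which would cut on $S$ a divisor of degree $3$ and square zero.

The class $jh-C$ contains a smooth irreducible curve $\Gamma$. For $n=3,6$ it has square $-2$, and Lemma \ref{gap}(2) applies. For $n=5$ it has square $2$ and degree $7$, and for $n=4$ it has square $6$ and degree $8$. In the last case it is not a reflection of $h$, because $(h-C)^2=-4$. So in both cases it is nef, and its degree is too small for \eqref{sd}.

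Let $X$ be the blow-up of $Q$ along $\Gamma$. The strict transform of $S$ is an anticanonical divisor isomorphic to $S$, and restriction identifies $\Pic(X)$ with $\Theta$. In particular every prime divisor of $X$ meets $S$. The class
$$N=-K_X|_S=3h-\Gamma=(3-j)h+C$$
is ample by Lemma \ref{gap}(2). It is base point free, since it has degree at least $4$ on every elliptic curve. As $H^1(\cO_X)=0$, the system $|-K_X|$ is base point free, and it is big.

The curves of anticanonical degree zero are disjoint from $S$, so they cannot cover a divisor. Let $X^+$ be obtained by flopping them, with $X^+=X$ if there are none. It is a smooth projective threefold \cite{ko1}, isomorphic to $X$ near $S$, with the same Picard group. It has an extremal contraction $\pi:X^+\to Y$ of a $K$-negative ray; when $X^+=X$ we take the one that does not lead back to $Q$. The pull-back of an ample class on $Y$ has the form
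$$T=\alpha(-K_{X^+})-\beta h,\qquad \alpha,\beta>0.$$

The curve $\Gamma+C$ is cut on $S$ by a hypersurface of degree $j$. This gives an effective divisor $D$ on $X^+$ with $D|_S=C$, which is therefore prime. We have $-K_{X^+}=(3-j)h+D$, so $T=\alpha D+\alpha'h$ for some $\alpha'$, and $T\cdot C\ge0$ forces $\alpha'>0$. Let $\ell$ be a curve contracted by $\pi$. The first expression for $T$ gives $h\cdot\ell>0$, and the second then gives $D\cdot\ell<0$. Hence $\pi$ is divisorial with exceptional divisor $D$. Moreover
$$K_{X^+}^2\cdot D=N\cdot C=4,\,2,\,3,\,4\qquad\text{for}\quad n=3,4,5,6.$$

By Mori's classification \cite{mo}, either $\pi$ blows up a smooth curve in a smooth threefold, or it contracts $D$ to a point. In the second case there are three possibilities: $K^2\cdot D=4$ and the point is smooth; $K^2\cdot D=2$, $D$ is a quadric of discrepancy one and the point is a terminal double point; or $K^2\cdot D=1$. The third does not occur. In the first, $\pi^*(-K_Y)=(3-j)h+3D$ would be primitive. Then $Y$ would be a smooth Fano threefold of Picard number one and index one, of degree $N^2+8=42$ or $24$. But such threefolds have degree at most $22$ \cite{ip}.

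So $\pi^*(-K_Y)=-K_{X^+}+D=(3-j)(h+jD)$, and $Y$ is a Fano threefold whose class group is generated by the Cartier class $H=h+jD$. If $n\neq4$, then $\pi$ blows up a smooth curve. Its nontrivial fibers have degree one on $S$, and none lies in $S$, since $H$ is ample there. So $\pi$ embeds $S$ in $Y$. If $n=4$, then $H\cdot C=0$ shows that $D$ is contracted to a point. The Cartier divisor $\pi(S)$ is smooth away from this point, hence normal, and it is the contraction of $C$. \qed

\section{Rational curves on Mukai varieties}

Let $M$ be the quintic del Pezzo threefold $V_5\subset\PP^6$, the Grassmannian $G(2,6)\subset\PP^{14}$, or the adjoint variety $G_2^{ad}\subset\PP^{13}$. By a {\it K3 section} of $M$ we mean a quadric section in the first case, and a two-dimensional linear section in the other two. Its degree is $2e$, with $e=5,7,9$ respectively.

\begin{prop}\label{uni}
Suppose that $M=V_5$ and $8\le\mu\le10$, or $M=G(2,6)$ and $\mu=8$, or $M=G_2^{ad}$ and $6\le\mu\le10$. Let $0<z<\mu/2$ be an integer, and put
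$$g=e+1+z(\mu-z),\qquad l=\mu-2z.$$
Then $\cN_{g,l}$ is unirational.
\end{prop}

\proof Put $H=L-zR$. Then $\langle L,R\rangle=\langle H,R\rangle$, with $H^2=2e$ and $H\cdot R=\mu$. Adjoin a class $C$ with $C^2=-2$, $C\cdot R=0$ and $H\cdot C=1,0,1$ respectively. The lattice $\langle H,C\rangle$ is the lattice $\Theta$ of the previous section, with $n=3,4,5$. By \eqref{proj},
$$q_\Theta(R)=2+\frac{2\mu^2}{n^2+12}>2.$$
So $\langle H,R,C\rangle$ has signature $(1,2)$ and is the Picard lattice of a K3 surface. Using reflections and a change of sign we may assume that $h$ is nef, and apply Proposition \ref{link}.

For $n=3$ the threefold $Y$ is $V_5$. For $n=4,5$ we use Mukai's classification of Fano threefolds, as proved in \cite{bkm}: a prime Fano threefold of genus $8$ or $10$ with factorial terminal singularities is a linear section of $G(2,6)$ or $G_2^{ad}$. In each case we get a K3 section $\bar S\subset M$ with at most one node.

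All small polarized deformations of $\bar S$ are again K3 sections. Indeed, the K3 sections have tangent space $H^0(N_{\bar S/M})$, and there is an exact sequence
$$H^0(N_{\bar S/M})\lra\operatorname{Ext}^1(\Omega_{\bar S},\cO_{\bar S})\lra H^1(T_M|_{\bar S}).$$
The polarized deformations form a hyperplane in the middle space, so it suffices to show that $h^1(T_M|_{\bar S})\le1$. Let $\dim M=r+2$, so that $T_M=\Omega_M^{r+1}(-K_M)$, and use the Koszul resolution of $\bar S$. We have $H^1(T_M)=0$, and the intermediate terms contribute nothing by Nakano vanishing. The last term contributes $H^{r+1}(\Omega^{r+1}_M)=\CC$, which proves the bound.

It follows that a Zariski dense set of points of $\cN_{g,l}$ come from smooth K3 sections $S$ with $\Pic(S)=\langle H,R\rangle$. By Lemma \ref{gap}, $R$ is a smooth rational curve of degree $\mu$ on such a surface. Put $i=2$ for $V_5$, and $i=1$ otherwise. We claim that $B=iH-R$ has $H^1(S,B)=0$.

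If $B^2\ge0$, then $B$ is nef by Lemma \ref{gap}(3), since $B^2\ne H^2$. If $B^2=-2$, it is a smooth rational curve by Lemma \ref{gap}(2). Otherwise $i=1$, $\mu=e+1$ and $B^2=-4$. Then $\chi(B)=0$ and $0<H\cdot B<\mu$. Every irreducible curve $C'$ on $S$ has degree at least $\mu$: either it is a multiple of $H$, or $(H\cdot C')^2-2eC'^2\ge\mu^2+4e$ with $C'^2\ge-2$. So neither $B$ nor $-B$ is effective, and the claim follows. Consequently the restriction
$$H^0(M,\cO(i))\lra H^0(R,\cO(i))$$
is surjective.

The smooth rational curves of degree $\mu$ in $M$ form an irreducible unirational family. This is due to Kim and Pandharipande \cite{kp} for homogeneous spaces, and to Fanelli, Gruson and Perrin \cite{fgp} for $V_5$. Over the nonempty open subset where the restriction above is surjective, the K3 sections containing the curve form a Zariski locally trivial Grassmann bundle. Its total space is irreducible and unirational. On the open subset where the section is smooth, $(R,S)\mapsto(S,H+zR)$ is a morphism to $\cN_{g,l}$, and we have seen that its image is dense. \qed

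\section{Pencils on threefolds of genus twelve}

\begin{theo}\label{main}
The moduli space $\cF_g$ is rationally connected for $2\le g\le28$, and for $g=30$ and $34$.
\end{theo}

For $g\le14$ and $g=16,18,20,22$ this follows from the unirationality results recalled in the Introduction. We treat all the other values with the following data.
$$\begin{array}{c|ccccc|cccc}
g & a&m&y&k&\delta & M&\mu&z&l\\ \hline
15&0&4&1&2&60& G_2^{ad}&6&1&4\\
17&0&6&1&4&80& G_2^{ad}&8&1&6\\
19&0&8&1&6&108& G_2^{ad}&10&1&8\\
21&0&10&1&8&144& V_5&8&3&2\\
23&1&11&1&11&121& G(2,6)&8&3&2\\
24&0&8&2&4&108& V_5&9&3&3\\
25&2&12&1&14&100& G_2^{ad}&8&3&2\\
26&0&9&2&5&125& V_5&9&4&1\\
27&0&8&3&2&108& V_5&10&3&4\\
28&0&10&2&6&144& G_2^{ad}&9&3&3\\
30&0&9&3&3&125& V_5&10&4&2\\
34&1&11&2&11&121& G_2^{ad}&10&4&2
\end{array}$$

The last four columns show, by Proposition \ref{uni}, that $\cN_{g,l}$ is unirational. The middle columns describe a curve $A$ of genus $a$ and degree $m$ on a K3 surface $(S,H)$ of genus $12$, and the class $L=H+yA$. Thus
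$$g=12+ym+y^2(a-1),\qquad k=L\cdot A,\qquad \delta=m^2-44(a-1).$$
Note that in every row the three numbers $4k$, $2kl$ and $l^2$ are smaller than $\delta$.

\medskip\noindent {\it Notation}. Consider the even lattice with basis $L,A_1,A_2,R$ and products
$$L^2=2g-2,\quad L\cdot A_i=k,\quad A_i^2=2a-2,\quad A_1\cdot A_2=2a,$$
$$L\cdot R=l,\quad A_i\cdot R=0,\quad R^2=-2.$$
If $a>0$ we call it $\Pi$, and put $C=R$; here $l=2$. If $a=0$ we let $\Pi$ be the rank five lattice obtained by adjoining a class $C$ with $C^2=-2$ and $L\cdot C=2$, orthogonal to $A_1,A_2,R$. Put
$$H_i=L-yA_i,\quad B_i=H_i-A_i,\quad \Lambda_i=\langle L,A_i\rangle,\quad \Theta_i=\langle H_i,C\rangle$$
for $i=1,2$, and $\Lambda_3=\langle L,R\rangle$. All these sublattices are primitive. We have $H_i^2=22$, $H_i\cdot A_i=m$ and $H_i\cdot C=2$. So $\Theta_i$ is the lattice $\Theta$ with $n=6$ and $h=H_i-2C$. Exchanging $A_1$ and $A_2$ is an isometry of $\Pi$.

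\medskip
We compute the two relevant forms by \eqref{proj}. Suppose first that $a=0$. Let $x_1,x_2,x_3$ be the coordinates of $\xi$ on $A_1,A_2,R$ in the first formula below, and on $A_2,R,C$ in the second. Then
\begin{equation}\label{forms}
q_{\Theta_1}(\xi)=2\sum x_j^2+\frac{(H_1\cdot\xi)^2}{24},\qquad
q_{\Lambda_1}(\xi)=2\sum x_j^2+\frac{2(H_1\cdot\xi)^2}{\delta}.
\end{equation}
The basis vectors have positive degrees, so both gaps are greater than $2$. For $a>0$ we get the following binary forms.
$$\begin{array}{c|c|c}
g & 24\,q_{\Theta_1}(uA_1+vA_2) & q_{\Lambda_1}(uA_2+vR)\\ \hline
23 & 121u^2+102uv+81v^2 & (28u^2+8uv+22v^2)/11\\
25 & 96u^2+48uv+52v^2 & (52u^2+28uv+48v^2)/25\\
34 & 121u^2+58uv+49v^2 & (20u^2+8uv+22v^2)/11
\end{array}$$
The minima in the middle column are $81$, $52$ and $49$. So the gap of $\Theta_1$ is again greater than $2$, while that of $\Lambda_1$ is at least $20/11$.

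All these forms are positive definite, so $\Pi$ is hyperbolic. Choose a K3 surface $S_0$ with $\Pic(S_0)=\Pi$, in such a way that $H_1-2C$ is nef. Let $s_0$ be its period.

\begin{lemm}\label{curves}
The class $L$ is ample on $S_0$. For $i=1,2$, the surface $(S_0,H_i)$ is an anticanonical divisor in a smooth prime Fano threefold $Y_i$ of genus $12$, and $A_i$, $B_i$ are classes of smooth irreducible curves.
\end{lemm}

\proof We take $i=1$ and drop the index. Proposition \ref{link} gives $Y$. Lemma \ref{gap}(1), applied to $\langle H,C\rangle$, shows that elliptic curves have $H$-degree at least $7$.

Suppose that $a=0$. Lemma \ref{gap} applies to $\Lambda=\langle H,A\rangle$, so $A$ is a smooth rational curve. The class $B$ is nef, since $0\le B^2=20-2m<H^2$. If it had the form \eqref{sd}, then $b=11-m\ge2$ and $11+b=H\cdot B>7b$, which is absurd.

Suppose that $a>0$. Then $B^2=0$, and $A\cdot B$ is $11$ for $a=1$ and $10$ for $a=2$. The square of $uA+vB$ is $22uv$ or $2u(u+10v)$, so $\Lambda$ has no class of square $-2$. If $A$ or $B$ is not nef, it is negative on a smooth rational curve $C'$. As $(A+B)\cdot C'>0$, we get $(A\cdot C')(B\cdot C')\le-2$. Formula \eqref{proj} gives $(C'_\Lambda)^2\le-4/11$, so $q_\Lambda(C')\le18/11$. This is less than the gap, so $C'\in\Lambda$, a contradiction. Thus $A$ and $B$ are nef. The exception \eqref{sd} could only concern $A$ when $a=2$, and it would give $12=H\cdot A>14$.

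In both cases $L=H+yA$ is ample, since $A$ is irreducible and $L\cdot A>0$.

Finally, let $w$ be an element of the Weyl group of $\Pi$, up to sign, such that $w(H_2-2C)$ is nef. By symmetry, the argument above shows that $w(L)$ is ample. As $L$ is ample too, $w$ is the identity. So the argument also applies to $i=2$. \qed

\medskip
Choose smooth curves in the classes $A_i$ and $B_i$. Let $Z_i$ be obtained from $Y_i$ by blowing up first $B_i$, and then the curve $A_i$ on the strict transform of $S_0$. The surface $S_0$ lifts to an anticanonical divisor of $Z_i$, with normal bundle $H_i-A_i-B_i=0$. So $(Z_i,S_0)$ is a block, and the image of $H^2(Z_i,\ZZ)=\Pic(Z_i)$ in $H^2(S_0,\ZZ)$ is $\Lambda_i$. In view of Theorem \ref{crit}, the next statement completes the proof of Theorem \ref{main}.

\begin{prop}\label{blocks}
The blocks $(Z_1,S_0)$ and $(Z_2,S_0)$ extend to families satisfying conditions {\rm (a)} and {\rm (b)} of Theorem \ref{crit}.
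\end{prop}

\proof We first show that $L$ lifts to an ample class, omitting the index $i$. Let $E_A$ and $E_B$ be the total transforms on $Z$ of the two exceptional divisors, so that $S_0=H-E_B-E_A$. Let $f:Z\to\PP^1$ be the pencil. For $0<\epsilon'\ll\epsilon\ll1$ the class
$$H-\epsilon E_B-\epsilon'E_A=\epsilon S_0+(1-\epsilon)H+(\epsilon-\epsilon')E_A$$
is ample. Hence $H+\eta E_A$ is $f$-ample for some $0<\eta<1$.

The rulings of $E_A$ have degree one on $S_0$, so $E_A\simeq A\times\PP^1$. A curve contracted by $f$ is thus either not contained in $E_A$, or numerically equivalent to $A$. Since $(H+yE_A)\cdot A=k>0$, the class $H+y'E_A$ is $f$-nef for some $y'>y$. It follows that $H+yE_A$ is $f$-ample. Adding a large multiple of $S_0$, we get an ample class that restricts to $L$.

By Beauville \cite{be}, the forgetful map from the deformations of a Fano threefold with a smooth anticanonical divisor, to those of the lattice polarized K3 surface, is smooth. So $(Y_i,S_0)$ deforms along with $S_0$ over a neighbourhood of $s_0$ in $\cD(\Lambda_i)$. The two curves follow, since $H^1(S_0,A_i)=H^1(S_0,B_i)=0$. Blowing them up gives a family of blocks. Ampleness is an open condition and the classes of $\Lambda_i$ come from the threefolds, so (a) holds.

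It remains to check (b), and by symmetry it is enough to consider $Z_1$. Suppose that $\xi=A_2$ or $\xi=R$ stays algebraic along the period curve. By analytic continuation it stays algebraic along every path of smooth members of the pencil. So its monodromy orbit is contained in $\Pic(S_0)=\Pi$. The monodromy fixes $\Lambda_1$ pointwise. Therefore all the classes in the orbit have the same projection $\xi_{\Lambda_1}$ and the same value of $q_{\Lambda_1}$. In particular the orbit is finite.

Each of these classes is, modulo $\Lambda_1$ and up to sign, one of the basis vectors of $\Pi/\Lambda_1$ used above. For $a=0$ this follows from \eqref{forms}, because $k^2,l^2<\delta$ gives $q_{\Lambda_1}(\xi)<4$. For $a>0$ it is read off from the three binary forms, which are reduced.

The sum of the orbit is monodromy invariant. By the global invariant cycle theorem \cite[4.1.1]{de} it comes from $H^2(Z_1,\QQ)$, so it vanishes modulo $\Lambda_1$. The orbit must then contain a class $\xi'\equiv-\xi$ modulo $\Lambda_1$, and
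$$2\xi_{\Lambda_1}=\xi+\xi'\in\Lambda_1.$$
Now write $\xi_{\Lambda_1}$ in the basis $L,A_1$. For $\xi=A_2$ the coefficient of $L$ is $2k/\delta$. For $\xi=R$ the coefficient of $A_1$ is $kl/\delta$. Both numbers lie strictly between $0$ and $1/2$, a contradiction. \qed

\begin{thebibliography}{99}

\bibitem{acm} M. Arap, J. Cutrone, N. Marshburn, {\it On the existence of certain weak Fano threefolds of Picard number two}, Math. Scand. {\bf 120} (2017), 68--86.

\bibitem{bkm} A. Bayer, A. Kuznetsov, E. Macr\`i, {\it Mukai models of Fano varieties}, arXiv:2501.16157.

\bibitem{be} A. Beauville, {\it Fano threefolds and K3 surfaces}, in The Fano Conference, Univ. Torino, 2004, 175--184.

\bibitem{bv} A. Bruno, A. Verra, {\it $\mathcal{M}_{15}$ is rationally connected}, in Projective varieties with unexpected properties, de Gruyter, 2005, 51--65.

\bibitem{chnp} A. Corti, M. Haskins, J. Nordstr\"om, T. Pacini, {\it Asymptotically cylindrical Calabi--Yau 3-folds from weak Fano 3-folds}, Geom. Topol. {\bf 17} (2013), 1955--2059.

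\bibitem{de} P. Deligne, {\it Th\'eorie de Hodge II}, Publ. Math. IHES {\bf 40} (1971), 5--57.

\bibitem{fgp} A. Fanelli, L. Gruson, N. Perrin, {\it Rational curves on $V_5$ and rational simple connectedness}, arXiv:1901.06930.

\bibitem{fv} G. Farkas, A. Verra, {\it The unirationality of the moduli space of K3 surfaces of genus 22}, arXiv:1910.10123.

\bibitem{fhm} M. Fortuna, M. Hoff, G. Mezzedimi, {\it Unirational moduli spaces of some elliptic K3 surfaces}, arXiv:2008.12077.

\bibitem{ghs} V. Gritsenko, K. Hulek, G. K. Sankaran, {\it The Kodaira dimension of the moduli of K3 surfaces}, Invent. Math. {\bf 169} (2007), 519--567.

\bibitem{hm} C. Hacon, J. McKernan, {\it On Shokurov's rational connectedness conjecture}, Duke Math. J. {\bf 138} (2007), 119--136.

\bibitem{hs} M. Hoff, G. Staglian\`o, {\it Explicit constructions of K3 surfaces and unirational Noether--Lefschetz divisors}, arXiv:2110.15819.

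\bibitem{hu} D. Huybrechts, Lectures on K3 surfaces, Cambridge University Press, 2016.

\bibitem{ip} V. Iskovskikh, Yu. Prokhorov, Fano varieties, Encyclopaedia Math. Sci. {\bf 47}, Springer, 1999.

\bibitem{ka} I. Karzhemanov, {\it On polarized K3 surfaces of genus 33}, arXiv:1102.1848.

\bibitem{kn} Y. Kawamata, Y. Namikawa, {\it Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi--Yau varieties}, Invent. Math. {\bf 118} (1994), 395--409.

\bibitem{kp} B. Kim, R. Pandharipande, {\it The connectedness of the moduli space of maps to homogeneous spaces}, in Symplectic geometry and mirror symmetry, World Scientific, 2001, 187--201.

\bibitem{ko1} J. Koll\'ar, {\it Flops}, Nagoya Math. J. {\bf 113} (1989), 15--36.

\bibitem{ko2} J. Koll\'ar, Rational curves on algebraic varieties, Springer, 1996.

\bibitem{lee} N.-H. Lee, {\it Calabi--Yau construction by smoothing normal crossing varieties}, arXiv:math/0604596.

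\bibitem{me1} J. Meng, {\it Projective models of genus 21 K3 surfaces}, arXiv:2611.20018.

\bibitem{me2} J. Meng, {\it Quiver representations on K3 surfaces}, arXiv:2612.20680.

\bibitem{mo} S. Mori, {\it Threefolds whose canonical bundles are not numerically effective}, Ann. of Math. {\bf 116} (1982), 133--176.

\bibitem{mu} S. Mukai, {\it New developments in the theory of Fano threefolds: vector bundle method and moduli problems}, Sugaku Expositions {\bf 15} (2002), 125--150.

\bibitem{nu} H. Nuer, {\it Unirationality of moduli spaces of special cubic fourfolds and K3 surfaces}, arXiv:1503.05256.

\bibitem{sd} B. Saint-Donat, {\it Projective models of K3 surfaces}, Amer. J. Math. {\bf 96} (1974), 602--639.

\bibitem{st} G. Staglian\`o, {\it Explicit computations with cubic fourfolds, Gushel--Mukai fourfolds, and their associated K3 surfaces}, arXiv:2204.11518.

\bibitem{ta} K. Takeuchi, {\it Some birational maps of Fano 3-folds}, Compositio Math. {\bf 71} (1989), 265--283.

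\bibitem{ty} A. Tyurin, {\it Fano versus Calabi--Yau}, in The Fano Conference, Univ. Torino, 2004, 701--734.

\end{thebibliography}

\end{document}
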